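\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\def\ii{\mathrm i}\def\Z{\mathbb Z}\def\N{\mathbb N}\def\R{\mathbb R}\def\T{\mathbb T}
\def\e{\varepsilon}\def\fe{\mathfrak e}\def\fm{\mathfrak m}
\def\cC{\mathcal C}\def\cG{\mathcal G}\def\cL{\mathcal L}\def\cM{\mathcal M}
\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cS{\mathcal S}\def\cT{\mathcal T}
\def\sq{\mathsf q}\def\spp{\mathsf p}
\title{Universal dynamics near KAM tori of the quintic NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the quintic nonlinear Schr\"odinger equation on the circle, with no potential or external parameter, contains every polynomial flow. Given a compact invariant set of a polynomial vector field, we construct an arbitrarily small degenerate KAM torus and an invariant set of analytic solutions converging to it. On this set the equation reproduces the given flow exactly and for all positive times, up to a change of time. In particular the equation can simulate a universal Turing machine.
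\end{abstract}

\section{Introduction}

This paper concerns the long time behavior of small solutions of
\begin{equation}\label{nls}
-\ii\partial_tu+\partial_{xx}u=\sigma|u|^4u,\qquad x\in\T=\R/2\pi\Z,\qquad\sigma=\pm1 .
\end{equation}
For $u=\sum u_je^{\ii jx}$ the equation reads $\dot u_j=\ii\,\partial\mathcal H/\partial\bar u_j$, where
$$
\mathcal H=\mathbb K+\frac\sigma3H_6,\qquad \mathbb K=\sum_j j^2|u_j|^2,\qquad H_6=\!\!\sum_{j_1+j_2+j_3=j_4+j_5+j_6}\!\!u_{j_1}u_{j_2}u_{j_3}\bar u_{j_4}\bar u_{j_5}\bar u_{j_6}.
$$
The mass $\mathbb L=\sum|u_j|^2$ and the momentum $\mathbb M=\sum j|u_j|^2$ are conserved. We work in the spaces $\ell_a$ of analytic functions with norm $\|u\|_a=\sum e^{a|j|}|u_j|$.

The linear frequencies are integers, so resonances govern the dynamics near zero. One would like to know which behaviors they can produce. Over infinite times, the known answers for \eqref{nls} consist mainly of invariant tori, of finite dimension \cite{KP,LY} or of full dimension \cite{BP}. Gr\'ebert and Thomann \cite{GT} found a pendulum inside the resonant system, and with it solutions whose modes beat for a long time; see also \cite{HT}. Haus and Procesi \cite{HP} proved that such beating persists forever, on secondary KAM tori. In two space dimensions, carefully designed resonant sets give growth of Sobolev norms \cite{CKSTT}, recently infinite cascades \cite{Chen}, and, for other resonant equations, chaotic-like exchanges over long finite times \cite{GGMP}.

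We show that for \eqref{nls} itself the answer includes every polynomial flow. Statements of this kind are called universality theorems. Pol\'a\v cik \cite{Pol} proved one for parabolic equations, Tao \cite{Tao} for systems of wave equations, and Torres de Lizaur \cite{TL} for the Euler equations. Cardona, Miranda and Peralta-Salas \cite{CMP} deduced from \cite{TL} that the Euler equations on a certain manifold are Turing complete. In these works the nonlinearity or the manifold is built from the flow to be realized. Here the equation and the domain are fixed, and only the initial datum is at our disposal.

\paragraph{Main results and strategy of the paper.}

\begin{theorem}\label{main}
Let $X$ be a polynomial vector field on $\R^l$, and let $\Lambda$ be a compact set with $e^{sX}\Lambda\subset\Lambda$ for all $s\ge0$. There exist $n\in\N$ and $a,\eta,C,\e_0>0$ such that the following holds for $\sigma=\pm1$ and all $0<\e<\e_0$. There are $\omega\in\R^n$, $\rho_0>0$, a real analytic embedding $U:\T^n\to\ell_a$ with $\|U\|_a\le C\e$, and a map
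$$\iota:\T^n\times(0,\rho_0]\times\Lambda\to\ell_a$$
which is a homeomorphism onto its image, with these properties.
\begin{itemize}
\item[$(i)$] $U(\varphi+\omega t)$ solves \eqref{nls} for every $\varphi\in\T^n$.
\item[$(ii)$] The solution with datum $\iota(\varphi,\rho,\xi)$ is, for all $t\geq0$,
\begin{equation}\label{conj}
u(t)=\iota\big(\varphi(t),\rho(t),e^{s(t)X}\xi\big),\qquad s(t)=\eta\log\frac{\rho}{\rho(t)} .
\end{equation}
Here $\rho(t)$ is strictly decreasing, and as $t\to\infty$ one has $t\rho(t)\to1$ and $\varphi(t)=\omega t+O(\log t)$.
\item[$(iii)$] $\iota(\varphi,\rho,\xi)=U(\varphi)+\rho V(\varphi)\fm(\xi)+O(\rho^{3/2})$. Here $\fm(\xi)\in\R^m$ is a list of monomials starting with $1,\xi_1,\dots,\xi_l$, and the real linear map $(DU(\varphi),V(\varphi)):\R^n\times\R^m\to\ell_a$ is injective.
\end{itemize}
\end{theorem}

Thus $u(t)$ approaches a quasi-periodic torus at the rate $1/t$, and its direction of approach obeys $\xi'=X(\xi)$ exactly, in a logarithmic time. For instance, $\Lambda$ can be the Lorenz attractor.

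\begin{corollary}\label{cor}
(a) For every smooth vector field on a closed manifold and every $r$, there are vector fields arbitrarily $C^r$-close to it whose flows are realized by \eqref{nls} as in \eqref{conj}. In particular every Anosov flow is realized up to orbit equivalence.

(b) There is one such map $\iota$, with $\Lambda=\mathbb S^{17}$, with the following property. To every Turing machine, input, and finite output string there correspond an explicit point $\xi\in\Lambda$ and an explicit open set $O\subset\Lambda$. The machine halts with that output if and only if the solution with datum $\iota(0,\rho_0,\xi)$ enters the relatively open set $\iota(\T^n\times(0,\rho_0]\times O)$.
\end{corollary}

\begin{proof}
By normal hyperbolicity, a smooth field on a closed manifold is a $C^r$-limit of fields conjugate to restrictions of polynomial fields to compact invariant submanifolds \cite[proof of Theorem 1.1]{TL}. This gives (a). By \cite[Theorem 4.1]{CMP}, there is a polynomial field on $\R^{18}$, tangent to $\mathbb S^{17}$, whose orbit through $\xi$ meets $O$ exactly when the machine halts with the given output. This gives (b).
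\end{proof}

\begin{remark}
The flow $X$ lives at a distance from the torus that tends to zero. We do not claim that it can be realized at a fixed amplitude. We also do not address the computability of $\iota$, since the torus is selected by a measure estimate.
\end{remark}

The model for the construction is the Hamiltonian $p\cdot Q(q)$, with $Q$ a homogeneous quadratic field on $\R^m$. It induces $\dot q=Q(q)$ on $\{p=0\}$, as in \cite[Proposition 1.1]{Tao}. A blow-up of the origin in the manner of McGehee \cite{McG} turns suitable fields $Q$ into arbitrary polynomial flows. So we look for a resonant torus with $m$ resonant angles $q$, whose normal form starts with $p\cdot Q(q)$ and a kinetic term. Its normal part is nilpotent, so it is as far as possible from the nondegenerate tori of \cite{HP}. Degenerate tori and their stable sets have been studied when the degenerate normal form is given, e.g.\ in \cite{DXL,CF}. Here we must produce that normal form from \eqref{nls}, exactly, with the amplitudes as the only parameters. We proceed as follows.
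\begin{enumerate}
\item We group the modes in pairs. Resonant sextuples then become three-term relations between pairs, and we show that these relations can be prescribed freely (Lemma \ref{pairs}).
\item We arrange the resonances in closed circuits. After averaging, each circuit contributes one prescribed harmonic of the resonant angles, with a strength controlled by two actions (Lemma \ref{average}).
\item These contributions can be adjusted to give $p\cdot Q(q)$. The set of actions which do so is a curved manifold (Lemma \ref{tuning}).
\item A KAM scheme keeps the adjustment exact. Curvature provides the Melnikov conditions (Section \ref{secKAM}).
\item We construct the solutions converging to the torus (Section \ref{secstable}).
\end{enumerate}
Steps 1--3 are the main new ingredients. Step 4 combines the counterterms of Moser \cite{Mo} with a nondegeneracy condition in the sense of R\"ussmann \cite{Ru}. We eliminate a dominant zero mode as in \cite{FGL}, and we measure Hamiltonians by the supremum of their coefficients as in \cite{FG}.

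\section{Functional setting and main Propositions}

\subsection{Functional setting}\label{setting}
Let $\cT\subset\Z\setminus\{0\}$ be a finite set of \emph{tangential sites}, with $|\cT|=d+m$. The phase variables are
$$(\theta,y)\in\T^d\times\R^d,\qquad(q,p)\in\R^m\times\R^m,\qquad w=(w_n)_{n\notin\cT\cup\{0\}}\in\ell_a .$$
The brackets are $\{\theta_j,y_j\}=\{q_i,p_i\}=1$ and $\{w_n,\bar w_n\}=\ii$. The momentum is $\pi\cdot y+\sum n|w_n|^2$ up to a constant, with $\pi\in\Z^d$. Put $w^+=w$ and $w^-=\bar w$. We consider real Hamiltonians
$$
H=\sum H_{k\mathsf{abc}}(n,\varsigma)\,e^{\ii k\cdot\theta}y^{\mathsf a}p^{\mathsf b}q^{\mathsf c}\,w_{n_1}^{\varsigma_1}\cdots w_{n_g}^{\varsigma_g}.
$$
The coefficients are symmetric in the pairs $(n_i,\varsigma_i)$ and vanish unless $\pi\cdot k+\sum\varsigma_in_i=0$. Additive constants are ignored. We set
$$
\|H\|_s=\sum_{k,\mathsf a,\mathsf b,\mathsf c,g}e^{s|k|}s^{|\mathsf a|+|\mathsf b|+|\mathsf c|+g}\sup_{(n,\varsigma)\in(\Z\times\{\pm\})^g}|H_{k\mathsf{abc}}(n,\varsigma)| .
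$$
In a Poisson bracket, conservation of momentum determines the contracted index $n$. Hence the usual Cauchy estimate holds: for $s_0/2\le s<s_1,s_2\le s_0$,
\begin{equation}\label{bracket}
\|\{F,G\}\|_s\le\frac{C\|F\|_{s_1}\|G\|_{s_2}}{(s_1-s)(s_2-s)} .
\end{equation}
It follows that $\|G\circ\Phi_F^t\|_{s-\delta}\le2\|G\|_s$ for $|t|\le1$ when $\|F\|_s\le\delta^2/C$, where $\Phi_F^t$ is the flow of $F$. Projections on sets of monomials do not increase the norm.

We always take $a$ so small that $a|\pi\cdot k|\le s_0|k|/8$. Then a Hamiltonian of finite norm has a bounded analytic vector field near the torus $\{y=p=q=w=0\}$, both in $\ell_a$ and in $\ell_{a/2}$. Solutions will be continuous in $\ell_a$ and $C^1$ in $\ell_{a/2}$, and our symplectic maps send such solutions to solutions.

If the coefficients depend on a parameter $I$ in a ball $\cO$, we replace their modulus by
$$\sup_\cO\big(|f|+\varrho|Df|+\tfrac12\varrho^2|D^2f|\big),\qquad 0<\varrho\le1,$$
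and write $\|H\|_{s,\varrho}$. This weight is submultiplicative, so the estimates above are unchanged.

\begin{definition}
The monomial $e^{\ii k\cdot\theta}y^{\mathsf a}p^{\mathsf b}q^{\mathsf c}w^\alpha\bar w^\beta$ has \emph{$w$-degree} $|\alpha|+|\beta|$ and \emph{degree} $2|\mathsf a|+|\mathsf b|+|\mathsf c|+|\alpha|+|\beta|$. It is \emph{removable} if its degree is at most $6$, its $w$-degree is at most $2$, and $(k,\alpha-\beta)\ne(0,0)$. The space of \emph{counterterms} is $\cC=\cC_0\oplus\cC_1$, where
$$
\cC_0={\rm span}\{p_i\},\qquad\cC_1={\rm span}\{q^{\mathsf c}:1\le|\mathsf c|\le4\}\oplus{\rm span}\{p_iq^{\mathsf c}:1\le|\mathsf c|\le2\}.
$$
\end{definition}

Every Hamiltonian below splits uniquely as
\begin{equation}\label{split}
H=\cN+\Pi_\cC H+P+Z,\qquad\cN=\omega\cdot y+\sum_n\Omega_n|w_n|^2 .
\end{equation}
Here $P=\Pi_{\rm rem}H$ is the removable part, and $Z$ collects all other monomials. The only monomials of degree at most two in $Z$ are the $p_ip_j$.

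\begin{definition}
$H$ is \emph{in normal form with field} $Q$ if $P=0$, $\Pi_\cC H=p\cdot Q(q)$, and $Z$ has finite norm.
\end{definition}

\begin{definition}
A submanifold $\cM$ of a vector space $E$ is \emph{curved in $E$} at a point if no nonzero linear functional on $E$ has a restriction to $\cM$ whose first and second derivatives both vanish at that point.
\end{definition}
This property is stable under $C^2$-small perturbations of $\cM$.

\subsection{Main Propositions}
Fix a homogeneous quadratic vector field $Q$ on $\R^m$. For $I\in\R^\cT$ write $N(I)=\sum_jI_j$.

\begin{proposition}\label{formanorm}
There exist the following objects:
\begin{itemize}
\item a set $\cT$ with $|\cT|>9$, an integer $r$, and constants $c,s_0>0$;
\item vectors $k_1,\dots,k_m\in\Z^\cT$ with coordinate sum zero, and a subset $\cT'\subset\cT$, such that $\Z^\cT=\cL\oplus\Z^{\cT'}$ with $\cL=\bigoplus_i\Z k_i$;
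\item a ball $\cO\subset\R^\cT$ with center $I^*$, and an analytic map $F:\cO\to\cC_1$.
\end{itemize}
They have the following property. Let $\mu$ be small, $0<\e\le\mu^{r+1}$ and $I\in\cO$. Then there is an analytic chart of the quotient of $\{\mathbb L=\e^2\}$ by the phase rotations in which \eqref{nls}, after multiplying time by a nonzero constant, has a Hamiltonian \eqref{split} such that:
\begin{itemize}
\item[$(i)$] with $\lambda_1=3\sigma\e^{-4}\mu^{-1}$ and $\lambda_2=6\mu^{-1}$,
\begin{align*}
\omega_j&=\lambda_1j^2+\lambda_2+6N(I)-18I_j+O(\mu)\qquad(j\in\cT'),\\
\Omega_n&=\lambda_1n^2+\lambda_2+6N(I)+O(\mu);
\end{align*}
\item[$(ii)$] $\Pi_\cC H=T+\beta$, where $T=c\mu^rp\cdot Q(q)$, and the components of $\beta$ in $\cC_0,\cC_1$ are
$$\beta^0=-18\sum_i(k_i\cdot I)p_i+O(\mu),\qquad\beta^1=\mu^r\big(F(I)+O(\mu)\big);$$
\item[$(iii)$] $\|P\|_{s_0,1}\le\mu^{4r}$ and $\|Z\|_{s_0,1}\le C$;
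\item[$(iv)$] the map $I\mapsto(k_1\cdot I,\dots,k_m\cdot I,F(I))$ vanishes and is a submersion at $I^*$, and its zero set $\cM$ is curved in $\cL^\perp$ at $I^*$.
\end{itemize}
All remainders are in $C^2(\cO)$, uniformly in $n,\mu,\e$. The chart covers functions with $\|u\|_a\le C\e$.
\end{proposition}

\begin{proposition}\label{KAM}
If $\mu$ is small enough, then for every $0<\e\le\mu^{r+1}$ there are $I\in\cO$ and an analytic symplectic map $\Phi$, close to the identity, such that $H\circ\Phi$ is in normal form with field $c\mu^rQ$. Its frequency vector $\omega$ is Diophantine.
\end{proposition}

For the last Proposition, let $G$ be a homogeneous quadratic field on $\R^m$ with $G_1=0$. Let $\Lambda'\subset\{q_1=1\}$ be compact and forward invariant under $G$. Choose $\eta>0$ with $\eta\sup_{\Lambda'}|DG|\le1/4$, and put
\begin{equation}\label{Q}
Q(q)=-q_1q+\eta\,G(q).
\end{equation}

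\begin{proposition}\label{stable}
Let $H$ be in normal form with the field \eqref{Q}. There are $\rho_0>0$ and a continuous injective map $\iota_0$ from $\T^d\times(0,\rho_0]\times\Lambda'$ to the phase space with the following properties.
\begin{itemize}
\item[$(i)$] The point $\iota_0(\theta,\rho,z)$ has angle $\theta$, and satisfies $q_1=\rho$, $q=\rho z+O(\rho^{3/2})$ and $(y,p,w)=O(\rho^2)$.
\item[$(ii)$] The solution through this point is $\iota_0(\theta(t),\rho(t),e^{s(t)G}z)$, with $s(t)=\eta\log(\rho/\rho(t))$. The function $\rho(t)$ is strictly decreasing, $t\rho(t)\to1$, and $\theta(t)=\omega t+O(\log t)$.
\end{itemize}
\end{proposition}

These Propositions are proved in Subsection \ref{prova1}, Section \ref{secKAM} and Section \ref{secstable}.

\subsection{Proof of Theorem \ref{main}}
We first make $X$ quadratic by the classical device of adding monomials. Let $D\ge1$ bound the degree of $X$, and let $\fm(\xi)=(\xi^\alpha)_{\alpha\in\{0,\dots,D\}^l}\in\R^m$, ordered as in the statement. The derivative of $\xi^\alpha$ along $X$ is $\sum_i\alpha_i\xi^{\alpha-e_i}X_i(\xi)$. This is a combination of products of two entries of $\fm(\xi)$. So $\fm$ conjugates $X$ to the restriction of a homogeneous quadratic field $G$ with $G_1=0$. Put $\Lambda'=\fm(\Lambda)$ and define $Q$ by \eqref{Q}.

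Apply Propositions \ref{formanorm} and \ref{KAM} with a fixed small $\mu$. In the original time, the reduced equation is in normal form with field $c'Q$ for some $c'\ne0$. The substitution $(q,p)\mapsto(q/c',c'p)$ makes $c'=1$. Proposition \ref{stable} then gives $\iota_0$.

It remains to restore the global phase $\gamma$. It is the angle conjugate to the mass, introduced in the proof of Lemma \ref{birk}, and $\dot\gamma=g$ for an analytic function $g$ on the reduced phase space. Since $\omega$ is Diophantine, on the torus we can write $g=\bar g+\omega\cdot\nabla\Gamma(\theta)$ with $\Gamma$ analytic. Put $\varphi=(\gamma-\Gamma(\theta),\theta)\in\T^{d+1}$. Then $\dot\varphi=(\bar g,\omega)$ on the torus, and $\dot\varphi=(\bar g,\omega)+O(1/t)$ along the solutions of Proposition \ref{stable}.

Let $\Psi(\varphi,y,q,p,w)\in\ell_a$ be the resulting chart of the mass sphere. Let $U$ and $V$ be the values of $\Psi$ and $\partial_q\Psi$ on the torus. Let $\iota$ be the image under $\Psi$ of $\iota_0(\theta,\rho,\fm(\xi))$ with the phase prescribed by $\varphi$. Properties $(i)$--$(iii)$ follow, with frequency vector $(\bar g,\omega)$. The map $\iota$ is continuous and injective. It is a homeomorphism onto its image because $\rho=q_1$ is continuous on the image and the other factors are compact. \qed

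\section{Birkhoff normal form}

\subsection{Resonances}
Let $Z_6$ be the part of $H_6$ supported on the \emph{resonant} sextuples, those with $j_1^2+j_2^2+j_3^2=j_4^2+j_5^2+j_6^2$. If an index occurs on both sides of a resonant sextuple, then the two triples agree up to order, and we call the sextuple \emph{trivial}. The trivial sextuples contribute
\begin{equation}\label{ap}
6\mathbb L^3-9\mathbb L\sum_j|u_j|^4+4\sum_j|u_j|^6 .
\end{equation}

\begin{lemma}\label{pairs}
Let $\cG$ be a finite set of pairwise linearly independent elements of a free abelian group of finite rank. There are distinct nonzero integers $j_\gamma^+,j_\gamma^-$, $\gamma\in\cG$, with the following properties. Let $\cS$ be the set of these integers, and put $\zeta_\gamma=u_{j_\gamma^+}\bar u_{j_\gamma^-}$ and $\zeta_{-\gamma}=\bar\zeta_\gamma$.
\begin{itemize}
\item[$(a)$] If five indices of a resonant sextuple lie in $\cS\cup\{0\}$, so does the sixth.
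\item[$(b)$] The nontrivial resonant monomials with all indices in $\cS\cup\{0\}$ are exactly the products $\zeta_\gamma\zeta_{\gamma'}\zeta_{\gamma''}$ with $\gamma,\gamma',\gamma''\in\pm\cG$ and $\gamma+\gamma'+\gamma''=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $K,E$ be two homomorphisms from the group to $\mathbb Q$, regarded as indeterminates. Put
$$s_\gamma=E(\gamma)/K(\gamma),\qquad j_\gamma^\pm=\tfrac12\big(s_\gamma\pm K(\gamma)\big).$$
Then $j^+_\gamma-j^-_\gamma=K(\gamma)$ and $(j^+_\gamma)^2-(j^-_\gamma)^2=E(\gamma)$. So the products in $(b)$ are resonant.

Choose $(K,E)$ outside the zero sets of finitely many nonzero rational functions. Then each relation considered below holds only if it holds identically in $(K,E)$. Finally, multiply all the $j^\pm_\gamma$ by a common denominator, which preserves resonances.

For a signed collection of indices in $\cS\cup\{0\}$, let $c^\pm_\gamma$ be the net multiplicity of $j_\gamma^\pm$. Put $A_\gamma=c^+_\gamma+c^-_\gamma$ and $B_\gamma=c^+_\gamma-c^-_\gamma$. The signed sum of the indices and the signed sum of their squares are
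$$
S_1=\tfrac12\sum A_\gamma s_\gamma+\tfrac12\sum B_\gamma K(\gamma),\qquad S_2=\tfrac14\sum A_\gamma\big(s_\gamma^2+K(\gamma)^2\big)+\tfrac12\sum B_\gamma E(\gamma).
$$
The functions $s_\gamma$ have poles on distinct hyperplanes $K(\gamma)=0$.

For $(b)$, the identity $S_1\equiv0$ gives $A_\gamma=0$ for all $\gamma$, and $\sum c_\gamma^+\gamma=0$. The net multiplicity of the index $0$ then vanishes too. Since $\sum|c_\gamma^+|\le3$ and $\cG$ is pairwise independent, either $c^+=0$ and the sextuple is trivial, or $c^+$ has exactly three nonzero entries, each equal to $\pm1$.

For $(a)$, choose the signs so that the sixth index is $S_1$, with $S_1^2\equiv S_2$. The parts of degree two and zero in $E$ give
$$
\Big(\sum A_\gamma s_\gamma\Big)^2\equiv\sum A_\gamma s_\gamma^2,\qquad\Big(\sum B_\gamma K(\gamma)\Big)^2\equiv\sum A_\gamma K(\gamma)^2 .
$$
The double poles in the first identity give $A_\gamma\in\{0,1\}$. Setting $E=K$ in it gives $\sum A_\gamma\in\{0,1\}$. If all $A_\gamma$ vanish, the second identity gives $S_1=0$. If $A_\gamma=1$ for one $\gamma$, it gives $S_1=j_\gamma^\pm$.
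\end{proof}

\subsection{Normal form near a constant solution}
For $v=(v_j)_{j\ne0}$ put $N=\sum|v_j|^2$. Call a factor $v_j$ or $\bar v_j$ \emph{external} if $j\notin\cS$. The Hamiltonians in which no monomial has exactly one external factor form a Lie algebra. Those in which every monomial has at least two external factors form an ideal in it. We write $\equiv$ for equality modulo this ideal.

\begin{lemma}\label{birk}
Fix $\cS$ as in Lemma \ref{pairs}, an integer $R\geq1$, and a ball in $\ell_a$. Let $\mu$ be small and $\e^4\le\mu^{R+3}$. The quotient of $\{\mathbb L=\e^2\}$ has analytic coordinates $v$ in that ball in which \eqref{nls}, after a constant change of time, has the Hamiltonian
\begin{equation}\label{Hbirk}
\lambda_1\mathbb K+\lambda_2N+W_4+\sum_{j=1}^R\mu^jW_{2j+4}+O(\mu^{R+1/2}),\qquad W_4=3N^2-9\sum_j|v_j|^4 .
\end{equation}
Each $W_{2j}$ is a homogeneous polynomial of degree $2j$ with bounded coefficients, independent of $\mu,\e$ and commuting with $\mathbb K,\mathbb M,N$. Moreover $W_{2j}\equiv0$ for $j\ge4$, and
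\begin{equation}\label{W6}
W_6\equiv4\sum_j|v_j|^6-4N^3+36\sum\zeta_\gamma\zeta_{\gamma'}\zeta_{\gamma''},
\end{equation}
where the last sum runs over the monomials of Lemma \ref{pairs}$(b)$.
\end{lemma}

\begin{proof}
Replace $u$ by $\e u$ and rescale time. The Hamiltonian becomes $\lambda\mathbb K+H_6$ with $\lambda=3\sigma\e^{-4}$. One Birkhoff step, whose divisors are nonzero integer multiples of $\lambda$, turns it into $\lambda\mathbb K+Z_6+O(\lambda^{-1})$. This step preserves $\mathbb L$ and $\mathbb M$. All remainders in this proof are measured in the norm of Subsection \ref{setting}, with no tangential variables.

On $\{\mathbb L=1\}$ write $u_0=\sqrt{1-N}e^{\ii\gamma}$ and $u_j=e^{\ii\gamma}v_j$. The $v_j$ are symplectic coordinates on the quotient, and \eqref{ap} becomes
$$1+6N+W_4+4\sum|v_j|^6-4N^3 .$$
Nontrivial monomials without the index $0$ commute with $N$ and have degree six. By Lemma \ref{pairs} they are $\equiv$ to the last term of \eqref{W6}; the factor $36$ counts the orderings of two triples of distinct indices.

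In the other nontrivial monomials, the index $0$ occurs once or twice, on one side only. So they have order at least four in $v$ and do not commute with $N$. By Lemma \ref{pairs} they are $\equiv0$.

Now perform Birkhoff steps with respect to $6N$, up to degree $2R+4$. The divisors are nonzero multiples of $6$. By induction, the generating polynomials have bounded coefficients, commute with $\mathbb K$ and $\mathbb M$, and are $\equiv0$. So they change neither $\lambda\mathbb K$ nor the class of the rest of the polynomial part modulo the ideal. Finally, replace $v$ by $\sqrt\mu\,v$ and rescale time by $\mu$. The remainder becomes $O(\mu^{R+1/2}+|\lambda|^{-1}\mu^{-2})$.
\end{proof}

\section{The resonant invariant subspace}

\subsection{The choice of the sites}
Let $\Gamma_0$ be the free abelian group with basis $e,f$ and $\gamma_{ih}$, for $1\le i\le m$ and $1\le h\le3$. Put $\gamma_{i4}=-\gamma_{i1}-\gamma_{i2}-\gamma_{i3}$, and let $\cG_0$ consist of these $4m+2$ elements. Any three of them are linearly independent.

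A \emph{label} is a pair $\mathsf L=(\kappa,h)$ with $\kappa\in\N^m\setminus\{0\}$ and $h\in\{0,\dots,m\}$. Its \emph{word} $g_1,\dots,g_b$ consists of $\kappa_i$ copies of $\gamma_{i1},\gamma_{i2},\gamma_{i3},\gamma_{i4}$ for each $i$, followed by $\gamma_{h1},-\gamma_{h1}$ if $h\neq0$. The length $b$ is even, and $\sum g_i=0$. Given $b'\ge2b$, consider the closed walk in $\Gamma_0$ with steps
$$
g_1,e,e,\ g_2,e,e,\ \dots,\ g_b,e,e,\ \underbrace{e,\dots,e}_{b'-2b},\ f,f,\ \underbrace{-e,\dots,-e}_{b'},\ -f,-f .
$$
Its vertices are distinct, and two of them differ by an element of $\pm\cG_0$ only if they are consecutive. Indeed, the two long sides have $f$-coordinates $0$ and $2$. On the first side, two vertices have the same $e$-coordinate only if a step $g_i$ joins them, and every odd $e$-coordinate occurs once.

A finite set $\mathfrak L$ of labels will be chosen in Lemma \ref{tuning}. Choose the numbers $b'$ so that all its walks have the same length $r=b+2b'+4$. For each $\mathsf L\in\mathfrak L$, adjoin a new generator $\tau_{\mathsf L}$ and start the walk at $\tau_{\mathsf L}$. Call the resulting cycle a \emph{circuit}. Denote its vertices by $\tau_{\mathsf L}=\nu_0,\nu_1,\dots,\nu_r=\nu_0$.

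Let $\cG$ be the union of $\cG_0$ and all the vertices. Its elements are pairwise independent. Looking at the coefficients of the $\tau_{\mathsf L}$, we see that every three-term relation in $\pm\cG$ involves two vertices of one circuit and one element of $\pm\cG_0$. So, for the set $\cS$ given by Lemma \ref{pairs}, the monomials in the last sum of \eqref{W6} are the \emph{links}
$$
\zeta_{\nu_{i-1}}\,\zeta_{\nu_i-\nu_{i-1}}\,\bar\zeta_{\nu_i},\qquad1\le i\le r,
$$
of the circuits, and their conjugates.

We call the sites $j^+_{\nu_i}$, $1\le i\le r-1$, \emph{relays}, and the sites $j^-_{\nu_i}$ their \emph{partners}. The set $\cT$ is $\cS$ without the relays. We write $v_j=\sqrt{I_j}e^{\ii\phi_j}$ for $j\in\cT$, and $v_n=w_n$ otherwise. Each relay occurs in exactly two links, once conjugated and once not.

Define $k_i\in\Z^\cT$ and $\psi_i$ by
$$\psi_i=k_i\cdot\phi=\arg\prod_{h=1}^4\zeta_{\gamma_{ih}},\qquad\cL=\bigoplus_i\Z k_i .$$
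The $k_i$ have disjoint supports and entries $0,\pm1$. The functions $e^{\ii\psi_i}$ commute with $\mathbb K,\mathbb M,N$. For a label $\mathsf L$ put
$$
M_{\mathsf L}(I)=|\zeta_{\tau_{\mathsf L}}|^2\prod_{i=1}^r|\zeta_{\nu_i-\nu_{i-1}}| .
$$
This is a product of powers of actions, of total degree $r+2$. We split $I=(A,\delta\hat I)$, where $A$ collects the actions of the partners and $\delta$ is a small parameter.

\subsection{Averaging}
\begin{lemma}\label{average}
Let $I^*\in(0,\infty)^\cT$ satisfy
\begin{equation}\label{module}
\{k\in\Z^\cT:k\cdot I^*=0\}=\cL .
\end{equation}
For actions near $I^*$ and small $w$, there is a symplectic map, $O(\mu)$-close to the identity, which brings \eqref{Hbirk} with $R=4r$ to
$$
\lambda_1\mathbb K+\lambda_2N+W_4+\sum_{j=1}^{4r}\mu^j\widetilde H_j+O(\mu^{4r+1/2}).
$$
The $\widetilde H_j$ commute with $\mathbb K,\mathbb M,N$. Their monomials of $w$-degree at most two depend on $\phi$ only through $\psi$. The restriction $h_j=\widetilde H_j|_{w=0}$ does not depend on $\psi$ for $j<r$, and
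\begin{equation}\label{hr}
h_r=h_r^0(I)+\sum_{\mathsf L=(\kappa,h)\in\mathfrak L}R_{\mathsf L}(I)M_{\mathsf L}(I)\cos(\kappa\cdot\psi).
\end{equation}
The $R_{\mathsf L}$ are real rational functions which do not depend on $I^*$. If the entries of $A$ are positive and distinct, then $R_{\mathsf L}(A,\delta\hat I)$ is analytic near $\delta=0$, and at $\delta=0$ it equals $R_*=2\cdot36^r(-18)^{1-r}$.
\end{lemma}

\begin{proof}
If $\mathsf m=g(I)e^{\ii k\cdot\phi}w^\alpha\bar w^\beta$ commutes with $N$, then
\begin{equation}\label{div}
\{\mathsf m,W_4\}=-18\ii\Big(k\cdot I+\sum_n(\alpha_n-\beta_n)|w_n|^2\Big)\mathsf m .
\end{equation}
The second term vanishes or has $w$-degree at least three. At each order $\mu^j$, $1\le j\le4r$, we therefore remove the monomials with $k\notin\cL$ and $w$-degree at most two, dividing them by $18\ii\,k\cdot I$. Only finitely many $k$ occur, so these divisors stay away from zero near $I^*$. The generating functions commute with $\mathbb K,\mathbb M,N$. This proves the first assertions.

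To compute $h_j$ we may work modulo the ideal, where the perturbation is $\mu W_6$. Each term of $\widetilde H_j$ is then built from $j$ monomials of \eqref{W6} by $j-1$ Poisson brackets, together with divisions by divisors and applications of \eqref{div}. Its weight under the rotations of the individual modes is the sum of the weights of the links used.

A term of $h_j$ has weight zero in every relay. Hence the net multiplicity of the links, counting conjugates negatively, is constant along each circuit. If the term depends on $\psi$, this constant is nonzero for some circuit, and so $j\ge r$. If $j=r$, the term uses each link of one circuit exactly once, or each conjugate link exactly once.

These $r$ links contain $2(r-1)$ relay factors. A bracket removes at most two of them, and \eqref{div} removes none. So each of the $r-1$ brackets contracts a relay, no tangential variable is differentiated, and the second term of \eqref{div} plays no role. The result is the product of the tangential factors of the links, times a rational function of the divisors. That product is $M_{\mathsf L}e^{\ii\kappa\cdot\psi}\prod_{i=1}^{r-1}A_i$, where $A_i$ is the action of the partner $j^-_{\nu_i}$. The factors $\ii$ from brackets and divisions cancel. This gives \eqref{hr}.

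The divisors that occur belong to proper strings of consecutive links, joined at relays. They have the form $\pm18(A_i-A_{i'})+O(\delta)$ or $\pm18A_i+O(\delta)$, with $i\ne i'$. Hence $R_{\mathsf L}$ is analytic near $\delta=0$.

It remains to find the value at $\delta=0$. It is produced by the same algorithm in the following linear model. The partners are the given functions $\sqrt{A_i}e^{-18\ii A_it}$. The other tangential factors of the $i$-th link, including the coefficient $36$, are a constant $b_i$. In variables $z_i$ obtained by rotating each relay with its partner, the model is autonomous, with Hamiltonian
$$
\sum_{i=1}^{r-1}18A_i|z_i|^2+2\mu\,{\rm Re}\Big(b_1\sqrt{A_1}\,\bar z_1+\sum_{i=2}^{r-1}b_i\sqrt{A_{i-1}A_i}\,z_{i-1}\bar z_i+b_r\sqrt{A_{r-1}}\,z_{r-1}\Big).
$$
The algorithm consists of affine changes of variables which remove the linear and off-diagonal terms. So the constant term it produces is the Taylor series in $\mu$ of the critical value of this Hamiltonian. By the Neumann series, the coefficient of $\mu^rb_1\cdots b_r$ in the critical value is
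$$(-1)^{r-1}\prod_{i=1}^{r-1}\frac{A_i}{18A_i}=(-18)^{1-r}.$$
The factors $36$ and the conjugate term give $R_*$.
\end{proof}

\subsection{The choice of the actions}
Fix $\psi^*\in\R^m$ with $\psi_1^*,\dots,\psi_m^*,2\pi$ rationally independent. Given a constant $c$, define by means of \eqref{hr}
\begin{equation}\label{F}
F(I)=\Pi_{\cC_1}h_r\Big(I+\sum_ip_ik_i,\ \psi^*+q\Big)-c\,p\cdot Q(q).
\end{equation}
The term $h_r^0$ does not contribute to $F$.

\begin{lemma}\label{tuning}
One can choose $\mathfrak L$, $c>0$ and $I^*$ so that \eqref{module} holds, $F(I^*)=0$, the restriction of $F$ to $\cL^\perp$ is a submersion at $I^*$, and its zero set is curved in $\cL^\perp$ at $I^*$.
\end{lemma}

\begin{proof}
\emph{Step 1: the labels.} Fix positive values of $\hat I$ on the sites of $\cG_0$, with $k_i\cdot\hat I=0$ for all $i$. Take the two actions of each pair $\gamma_{i1}$ different. Put $p=\delta\hat p$. For $\mathsf L=(\kappa,h)$,
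$$
\frac{M_{\mathsf L}(\hat I+\sum\hat p_ik_i)}{M_{\mathsf L}(\hat I)}=1+\sum_i\kappa_ia_i\hat p_i+a'_h\hat p_h+O(|\hat p|^2).
$$
The numbers $a_i,a'_i$ depend only on the actions just fixed. We have $a'_i\ne0$, since $a'_i$ is the difference of the reciprocals of the two actions of $\gamma_{i1}$. The term $a'_h\hat p_h$ is absent if $h=0$. Set
$$
\mathsf v_{\mathsf L}=\Pi_{\cC_1}\Big[\Big(1+\sum_i\kappa_ia_i\hat p_i+a'_h\hat p_h\Big)\cos\big(\kappa\cdot(\psi^*+q)\big)\Big].
$$
Let $\ell\ne0$ be a linear functional on $\cC_1$. There are real polynomials $f_0,\dots,f_m$, not all zero, such that $\ell(\mathsf v_{(\kappa,h)})={\rm Re}\big(\mathsf P_h(\kappa)e^{\ii\kappa\cdot\psi^*}\big)$, where
$$
\mathsf P_0(\kappa)=f_0(\ii\kappa)+\sum_i\kappa_ia_if_i(\ii\kappa),\qquad \mathsf P_h(\kappa)=\mathsf P_0(\kappa)+a'_hf_h(\ii\kappa)\quad(h\ge1).
$$
Hence some $\mathsf P_h$ is nonzero. Pick $\kappa^0\in\N^m\setminus\{0\}$ at which its top degree part does not vanish. The numbers $e^{\ii n\kappa^0\cdot\psi^*}$ are dense in the unit circle, so $\ell(\mathsf v_{(n\kappa^0,h)})<0$ for some $n$.

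By compactness of the unit sphere of functionals, there is a finite set $\mathfrak L$ such that every $\ell\neq0$ is negative on some $\mathsf v_{\mathsf L}$ with $\mathsf L\in\mathfrak L$. The convex cone generated by these vectors is then all of $\cC_1$. In particular it contains $-\sum\mathsf v_{\mathsf L}$. So every element of $\cC_1$ is a combination of the $\mathsf v_{\mathsf L}$ with strictly positive coefficients. We fix this $\mathfrak L$, and with it $r$, $\cS$ and $\cT$.

\emph{Step 2: the limit $\delta=0$.} Take $A$ with positive distinct entries, and $c=\delta^{r+1}$. By Lemma \ref{average}, $\delta^{-r-2}F$, written in the variables $\hat p,q$, is analytic in $(A,\hat I,\delta)$. At $\delta=0$ it equals
$$
\hat F=R_*\sum_{\mathsf L}M_{\mathsf L}(\hat I)\,\mathsf v_{\mathsf L}-\hat p\cdot Q(q).
$$
Let $t_{\mathsf L},t'_{\mathsf L}$ be the two rescaled actions of the pair $\tau_{\mathsf L}$. They enter $\hat F$ only through the factor $t_{\mathsf L}t'_{\mathsf L}$ of $M_{\mathsf L}$. By Step 1 we can choose them positive with $\hat F=0$, and the derivative of $\hat F$ in these variables is onto.

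We claim that $\{\hat F=0\}\cap\cL^\perp$ is curved at this point. Let $\ell$ be a functional on $\cL^\perp$ whose restriction has vanishing first and second derivatives there. The zero set contains the hyperbola $s\mapsto(e^st_{\mathsf L},e^{-s}t'_{\mathsf L})$, with all other variables fixed. Its velocity and acceleration span the $(t_{\mathsf L},t'_{\mathsf L})$-plane. So $\ell$ vanishes on each of these planes. The projection of the zero set along these planes is a submersion. Hence $\ell=0$.

\emph{Step 3.} Fix $\delta>0$ small. By the implicit function theorem, $\{F=0\}\cap\cL^\perp$ contains an analytic piece of manifold at every point of which $F$ is a submersion and the manifold is curved. If $k\in\Z^\cT\setminus\cL$, then $k\cdot I$ is a nonzero functional on $\cL^\perp$. It is therefore not constant on any open subset of this manifold, and it vanishes only on a null set. Almost every point of the manifold satisfies \eqref{module}, and we take one as $I^*$.
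\end{proof}

\subsection{Proof of Proposition \ref{formanorm}}\label{prova1}
Take the objects of Lemma \ref{tuning}, which gives $(iv)$. Apply Lemma \ref{birk} with $R=4r$, and then Lemma \ref{average}. Obtain $\cT'$ from $\cT$ by deleting one site from the support of each $k_i$. Put $\theta=(\phi_j)_{j\in\cT'}$ and $q=\psi-\psi^*$. For $I$ in a small ball $\cO$ around $I^*$, write the actions as $I+y+\sum p_ik_i$ with $y\in\R^{\cT'}$. These coordinates are symplectic.

The functions $\mathbb K,\mathbb M,N$ do not depend on $p$. Differentiating $\lambda_1\mathbb K+\lambda_2N+W_4$ gives $(i)$ and the formula for $\beta^0$. The formula for $\beta^1$ follows from \eqref{F}, since $h_j$ does not depend on $\psi$ for $j<r$.

A monomial of $\widetilde H_j$ with $w$-degree at most two does not depend on $\theta$. It commutes with $N$ and $\mathbb M$, which forces $\alpha=\beta$. So all removable monomials come from the remainder $O(\mu^{4r+1/2})$, and $(iii)$ follows. Everything is analytic in the actions on a domain independent of $\mu$ and $\e$. So after reducing $s_0$ and $\cO$, the bounds also hold in $C^2(\cO)$. \qed

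\section{KAM theorem}\label{secKAM}

\subsection{Technical set-up}
The counterterm $\beta$ is small only near a manifold which moves at each step. We therefore cut off both $\beta$ and the small divisors. This gives an iteration defined for all $I\in\cO$. We then find a value of $I$ at which no cut-off ever acts. Constants do not depend on $\mu$, $\e$ or the step $\nu$. Put $\tau=2d+4$ and
$$
\fe_0=\mu^{4r},\quad\fe_{\nu+1}=\fe_\nu^{9/8},\quad\varrho_\nu=\fe_\nu^{1/4},\quad K_\nu=\fe_\nu^{-1/(10b)},\quad s_{\nu+1}=s_\nu-K_\nu^{-1/2}.
$$
Here $b\ge\tau+1$ is a large exponent depending only on $d$. For small $\mu$ we have $s_\nu>s_0/2$. Let $\chi$ be a smooth even function, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$.

\subsection{The iterative algorithm}
Assume that $H_\nu=\cN_\nu+T+\beta_\nu+Z_\nu+P_\nu$ is split as in \eqref{split}, with
$$\|P_\nu\|_{s_\nu,\varrho_\nu}\le\fe_\nu,\qquad\|Z_\nu\|_{s_\nu,\varrho_\nu}\le C .$$
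Assume also that $\beta_\nu$, $\omega_\nu-\omega_0$ and $\Omega_\nu-\Omega_0$ are bounded in $C^2(\cO)$. This holds for $\nu=0$. We now drop the index $\nu$.

Let $\Pi$ be the projection on the removable monomials with $|k|\le K$. On them, $\mathcal D=\{\cN,\cdot\}$ is multiplication by $-\ii\Delta_{k,l}$, where
$$\Delta_{k,l}=k\cdot\omega+l\cdot\Omega,\qquad l=\alpha-\beta,\quad|l|\le2 .$$
Let $\mathcal D^+$ be multiplication by $\ii(1-\chi(K^\tau\Delta_{k,l}))/\Delta_{k,l}$. The derivatives of $\Delta_{k,l}$ in $I$ are $O(K)$, so $\mathcal D^+$ has norm at most $CK^{3\tau+2}$.

The operator $\mathcal K=\Pi\{T+Z,\cdot\}$ is strictly triangular. Indeed, monomials of degree at least three raise the degree, while $p_ip_j$ preserves the degree and raises the degree in $p$. So $(\mathcal K\mathcal D^+)^{49}=0$ on the range of $\Pi$. Define
\begin{gather*}
S=-\mathcal D^+\sum_{j=0}^{48}(-\mathcal K\mathcal D^+)^j\,\Pi P,\qquad L=-\Pi\big(P+\{T+Z,S\}\big),\\
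\beta^\chi=\chi(|\beta|^2/\varrho^2)\beta,\qquad H^\flat=T+Z+\beta^\chi+P,\\
H_+=H+L+\{H^\flat,S\}+\int_0^1(1-t)\big\{L+\{H^\flat,S\},S\big\}\circ\Phi_S^t\,dt .
\end{gather*}
Suppose that at some $I$ we have
\begin{equation}\label{good}
|\beta|\le\varrho/2\qquad\text{and}\qquad|\Delta_{k,l}|\ge K^{-\tau}\ \text{ on the range of }\Pi .
\end{equation}
Then $\beta^\chi=\beta$ and $\{\cN,S\}=L$. By Taylor's formula, $H_+=H\circ\Phi_S^1$ at this $I$.

We now estimate $H_+$ for all $I$. The $C^2$ bound on $\beta$ gives $\|\beta^\chi\|_{s,\varrho}\le C\varrho$. We apply \eqref{bracket} a bounded number of times, each time losing a fixed fraction of $K^{-1/2}$ in $s$. For $b$ large enough, this gives
\begin{equation}\label{incr}
\|S\|_{s_+,\varrho}+\|H_+-H\|_{s_+,\varrho}\le K^b\fe=\fe^{9/10}.
\end{equation}
The new removable part $P_+$ is the sum of three kinds of terms:
\begin{itemize}
\item the tail $(\Pi_{\rm rem}-\Pi)(P+\{T+Z,S\})$, which has only harmonics $|k|>K$;
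\item the term $\Pi_{\rm rem}\{\beta^\chi,S\}$;
\item terms of second order in $P$.
\end{itemize}
Therefore
$$
\|P_+\|_{s_+,\varrho}\le K^b\big(e^{-\sqrt K/2}\fe+\varrho\fe+\fe^2\big)\le\fe^{9/8}.
$$
By \eqref{incr}, the increments of $\beta,\omega,\Omega$ are $O(\fe^{9/10})$ in $C^0$. In $C^2$ they are $O(\varrho^{-2}\fe^{9/10})=O(\fe^{2/5})$. These increments are summable, so the induction closes. The limit $\beta_\infty$ exists in $C^2(\cO)$, and uniformly in $\nu$ and $n$,
\begin{equation}\label{limit}
|\beta_\infty-\beta_0|_{C^2}+|\omega_\nu-\omega_0|_{C^2}+|\Omega_{\nu,n}-\Omega_{0,n}|_{C^2}=O(\mu^{8r/5})=o(\mu^r).
\end{equation}

\subsection{Proof of Proposition \ref{KAM}}
By \eqref{limit} and Proposition \ref{formanorm}$(ii)$, the map $(\beta_\infty^0,\mu^{-r}\beta_\infty^1)$ converges in $C^2$ to $((-18k_i\cdot I)_i,F)$ as $\mu\to0$. Let $x\mapsto I(x)$ be an analytic parametrization of $\cM$ over a small ball $\mathcal B$, with $I(0)=I^*$. By the implicit function theorem, $\beta_\infty$ vanishes along a map $I_\infty:\mathcal B\to\cO$ with $|I_\infty-I|_{C^2}=o(1)$. Along this map,
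$$|\beta_\nu|\le C\sum_{j\ge\nu}\fe_j^{9/10}\le\varrho_\nu/2 .$$
So the first condition in \eqref{good} holds at every step.

For the second condition, consider first $k=0$. Conservation of momentum forces $l=\pm(e_n+e_{-n})$. Then $|\Delta_{0,l}|\ge2|\lambda_1|-2\lambda_2-C\ge1$.

Next let $k\ne0$. We consider all $l$ allowed by conservation of momentum, and also $l=0$. If $|\Delta_{k,l}|\le1$, then Proposition \ref{formanorm}$(i)$ and $|\lambda_1|\ge\lambda_2\ge1$ give $|\sum l_nn^2|\le C|k|$. We also have $|\sum l_nn|\le C|k|$. Hence $l$ is supported in $|n|\le C|k|$. Since one index of $l$ determines the other, at most $C|k|$ values of $l$ matter.

View $k$ as an element of $\Z^{\cT'}\subset\Z^\cT$. Put $\Sigma=\sum k_j+\sum l_n$ and $\mathsf a_{k,l}=6\Sigma\,(1,\dots,1)-18k\in\Z^\cT$. By Proposition \ref{formanorm}$(i)$ and \eqref{limit}, in $C^2(\mathcal B)$ and uniformly in $\nu$,
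\begin{equation}\label{melni}
\Delta^{(\nu)}_{k,l}(I_\infty(x))={\rm const}+\mathsf a_{k,l}\cdot I(x)+o(1)|k| .
\end{equation}

We claim that $\mathsf a_{k,l}$, as a functional on $\cL^\perp$, has norm at least $c_0|k|$ for some $c_0>0$. Suppose that $\mathsf a_{k,l}$ lies in the real span of $\cL$. Its coordinates then add up to zero, which means $\Sigma(|\cT|-3)=-3\sum l_n$. Since $|\cT|>9$, this forces $\Sigma=0$. Then $k$ lies in the span of $\cL$, so $k=0$, a contradiction. For $l=0$ the same computation works with real $k$, so $k\mapsto\mathsf a_{k,0}$ is injective modulo the span of $\cL$. Since $\mathsf a_{k,l}-\mathsf a_{k,0}$ takes finitely many values, the claim follows.

Now we use that $\cM$ is curved at $I^*$. After shrinking $\mathcal B$, compactness gives $c_1>0$ with the following property. For every unit functional $\mathsf a$ on $\cL^\perp$, there is a direction in which the first or the second derivative of $\mathsf a\cdot I(x)$ has modulus at least $c_1$ on all of $\mathcal B$. For small $\mu$, the function \eqref{melni} therefore has a first or second directional derivative of modulus at least $c_0c_1/2$ on $\mathcal B$. By Fubini's theorem, it is smaller than $K_\nu^{-\tau}$ in modulus on a set of measure at most $CK_\nu^{-\tau/2}$. Summing over $\nu$, $0<|k|\le K_\nu$ and $l$, the excluded set has measure at most
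$$
C\sum_\nu K_\nu^{d+1-\tau/2}=C\sum_\nu K_\nu^{-1},
$$
which tends to zero with $\mu$.

Take $I=I_\infty(x)$ with $x$ not excluded. Then \eqref{good} holds at every step, so $H_{\nu+1}=H_\nu\circ\Phi^1_{S_\nu}$. By \eqref{incr}, the compositions of these maps converge to an analytic symplectic map $\Phi$ close to the identity. The limit $H\circ\Phi$ has $P=0$ and $\beta=0$. Finally, for $0<|k|\le K_\nu$, the limit frequency satisfies
$$|k\cdot\omega_\infty|\ge K_\nu^{-\tau}-CK_\nu\fe_\nu^{9/10}\ge\tfrac12K_\nu^{-\tau}.$$
Since $K_{\nu+1}=K_\nu^{9/8}$, it is Diophantine. \qed

\section{The solutions converging to the torus}\label{secstable}

We prove Proposition \ref{stable}. By the definition of normal form, every monomial of $Z$ is of one of the following types:
\begin{itemize}
\item $p_ip_j$;
\item $p^{\mathsf b}q^{\mathsf c}$ with $2|\mathsf b|+|\mathsf c|\ge5$;
\item $y^{\mathsf a}p^{\mathsf b}q^{\mathsf c}$ with $\mathsf a\ne0$ and degree at least three;
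\item $|w_n|^2$ times a nonconstant monomial in $(y,p,q)$, of total degree at most six; we write the sum of these terms as $\sum D_n(y,p,q)|w_n|^2$;
\item a monomial of degree at least seven, or of $w$-degree at least three.
\end{itemize}
Only the last type depends on $\theta$. The $D_n$ are real polynomials with uniformly bounded coefficients.

\paragraph{Construction.} Fix $(\theta_0,\rho,z)$ and put $t_0=1/\rho$. The curve $z(t)=e^{\eta\log(t/t_0)G}z$ satisfies $t\dot z=z+Q(z)$, so $z(t)/t$ solves $\dot q=Q(q)$. For $t\ge t_0$ we look for a solution of the form
$$
\theta=\theta_0+\omega(t-t_0)+\vartheta,\qquad q=t^{-1}(z(t)+\sq),\qquad p=t^{-2}\spp .
$$
We seek it in the unit ball of the norm
\begin{equation}\label{ball}
\sup_{t\ge t_0}\max\big(t^{-1/4}|\vartheta|,\ t^{1/2}|\sq|,\ t^{3/4}|\spp|,\ t^4|y|,\ t^4\|w\|_a\big).
\end{equation}
Let $D(t)={\rm diag}\,D_n(0,0,z(t)/t)$. By \eqref{Q} and the list above, Hamilton's equations take the form
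\begin{align*}
\dot\vartheta&=O(t^{-1}),\qquad\dot y=O(t^{-6}),\qquad\dot w=\ii(\Omega+D(t))w+O(t^{-11/2}),\\
t\dot\sq&=-\sq_1z+\eta DG(z)\sq+O(t^{-3/4}),\\
t\dot\spp&=3\spp+(z\cdot\spp)e_1-\eta DG(z)^T\spp+O(t^{-1}).
\end{align*}
On the ball, each remainder obeys the stated bound, and so does its Lipschitz constant with respect to \eqref{ball}. Here the dependence on $\vartheta$ costs a factor $t^{1/4}$. The terms of the last type absorb it, since they contribute $O(t^{-7})$ to $\dot y$ and $O(t^{-6})$ to $\dot w$, $\dot q$ and $\dot p$.

Treat the remainders as sources. Integrate the equations for $\vartheta$ and $\sq_1$ forward from $t_0$, with zero data. Integrate all the others backward from infinity. Since $G_1=0$, the linear part is triangular:
\begin{itemize}
\item The first component of $\sq$ solves $t\dot\sq_1=-\sq_1+O(t^{-3/4})$.
\item The other components of $\sq$ are driven by $\sq_1$. Their backward propagator from $t'$ to $t\le t'$ has norm at most $(t'/t)^{1/4}$.
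\item The equation for $\spp$ is expanding, with exponents at least $11/4$.
\item The propagator for $w$ is an isometry of $\ell_a$.
\end{itemize}
We obtain
\begin{equation}\label{better}
|\vartheta|\le C\log\frac t{t_0},\quad|\sq|\le Ct^{-3/4},\quad|\spp|\le Ct^{-1},\quad|y|\le Ct^{-5},\quad\|w\|_a\le Ct^{-9/2}.
\end{equation}
The same estimates hold for differences. So the integral operator has size and Lipschitz constant $O(t_0^{-1/4})$ in the norm \eqref{ball}. For small $\rho$ it has a unique fixed point in the ball.

Every solution in the ball with $\vartheta(t_0)=0$ and $\sq_1(t_0)=0$ is this fixed point. Indeed, no nonzero homogeneous solution of the equations integrated backward decays fast enough to lie in the ball.

Define $\iota_0(\theta_0,\rho,z)$ as the value of this solution at time $t_0$. Property $(i)$ is immediate. By dominated convergence, each Picard iterate depends continuously on $(\theta_0,\rho,z)$, locally uniformly in $t-t_0$. The iterates converge uniformly, so $\iota_0$ is continuous.

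\paragraph{Invariance.} By \eqref{better}, $\dot q_1=-q_1^2+O(t^{-3})<0$ and $tq_1\to1$. Fix $t_1\ge t_0$ and put $t_1'=1/q_1(t_1)$. Then $t_1'\ge t_0$ and $t_1'-t_1=O(t_1^{1/4})$.

Shift the solution in time so that $t_1$ becomes $t_1'$, and keep the same curve $z(t)$. For $t\ge t_1'$ this changes $\sq$ by $O(t_1^{1/4}/t)=O(t^{-3/4})$. So the shifted solution satisfies \eqref{better} with a larger constant. It therefore lies in the ball associated with $(\theta(t_1),1/t_1',z(t_1'))$, and it satisfies the corresponding initial conditions. By uniqueness, the state at time $t_1$ is
$$\iota_0\big(\theta(t_1),q_1(t_1),z(t_1')\big),\qquad z(t_1')=e^{\eta\log(\rho/q_1(t_1))G}z .$$
This is property $(ii)$, with $\rho(t)=q_1(t_0+t)$.

\paragraph{Injectivity.} The coordinates $\theta$ and $q_1$ of $\iota_0(\theta_0,\rho,z)$ determine $\theta_0$ and $\rho$. Suppose that $z$ and $z'$ give the same point. They then give the same solution, so $|z(t)-z'(t)|\le2t^{-1/2}$. On the convex hull of $\Lambda'$, the field $\eta G$ has Lipschitz constant at most $1/4$. By Gronwall's inequality,
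$$|z-z'|\le(t/t_0)^{1/4}|z(t)-z'(t)|\longrightarrow0\qquad(t\to\infty).$$
Hence $z=z'$. \qed

\end{document}
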